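\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\X{\mathcal X}
\def\Dc{\mathcal D}
\def\d{\,\mathrm d}
\def\i{\mathrm i}
\def\e{\mathrm e}
\def\ep{\varepsilon}
\newcommand\jb[1]{\langle #1\rangle}
\newcommand\tn[1]{|\!|\!| #1|\!|\!|}
\let\Re\relax\let\Im\relax
\DeclareMathOperator{\Re}{Re}
\DeclareMathOperator{\Im}{Im}

\title{Nonlinear Landau damping near superconducting states\\ of the time-dependent BCS equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that superconducting states of the translation-invariant time-dependent BCS equation are asymptotically stable under radial perturbations. The pair interaction is general, subject to non-degeneracy and Penrose type conditions, and the gap function converges modulo its phase at the optimal rate $t^{-3/2}$. We verify the conditions for a class of separable interactions at arbitrary coupling and temperature, and for local potentials with one radial bound state at low density. The proof combines a diagonalisation of the system with a half-order derivative in time, which removes the non-integrable contribution of the pair-breaking threshold.
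\end{abstract}

\noindent{\it Key words:} BCS theory, Landau damping, asymptotic stability, diagonalisation, dispersive estimates.
\quad{\it MSC:} 35B40, 35Q40, 82D55.

\section{Introduction}

We study the large time behaviour of the translation-invariant time-dependent BCS, or Bogoliubov--de Gennes, equation. In Anderson's pseudospin variables \cite{And} this is the Cauchy problem
\begin{equation}\label{eq:CP}
\partial_tS=b\times S,\qquad b=(-WS_1,\,-WS_2,\,p^2),\qquad S(0,\cdot)=S_{\rm in},
\end{equation}
for $S(t,p)\in\R^3$, $p\in\R^3$. The integral operator $W$ is the pair interaction, and $\Delta=b_1+\i b_2$ is the gap function. The matrix form of the equation used in \cite{FHSS} is recovered by expanding the density matrix in Pauli matrices, up to a uniform rotation and a factor $2$ in time. Equation \eqref{eq:CP} is Hamiltonian and conserves $|S(t,p)|$ for each $p$. The question is whether the gap of a perturbed superconducting state nevertheless relaxes.

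The question goes back to Volkov and Kogan \cite{VK}. For a constant interaction kernel they solved the linearised equation and found oscillations decaying like $t^{-1/2}$. The constant kernel is completely integrable, and its nonlinear dynamics has been described on this basis in the physics literature, see \cite{YTA}, \cite{BL06}, \cite{YDGF}. Gurarie \cite{Gur} found the exponent $3/2$ for this model when the chemical potential is negative.

Momentum-dependent interactions are in general not integrable, and they behave differently. By linear analysis of particle-hole symmetric models, Barankov and Levitov \cite{BL07} showed that an undamped amplitude (Higgs) mode may appear, and Barankov \cite{Bar} observed that this mode may instead become a virtual state, with decay faster than $t^{-1/2}$. Scaramazza, Smacchia and Yuzbashyan \cite{SSY} found relaxation to a non-zero gap in simulations of non-integrable models and analysed its linear stability.

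On the rigorous side, the equilibrium theory for general interactions was developed in \cite{HHSS}, and the low density limit of the dynamics in \cite{HS}. Frank, Hainzl, Schlein and Seiringer \cite{FHSS} proved that near the critical temperature the modulus of the order parameter stays approximately constant for all times. Their result gives no convergence, and it shows that linearisation of \eqref{eq:CP} can be misleading. As far as we know, relaxation near a superconducting state has not been proved for any non-integrable interaction.

The problem is one of nonlinear Landau damping. That theory is well developed for homogeneous plasmas \cite{MV} and for Fermi gases without pairing \cite{LS}, \cite{NY}. Near a state with broken symmetry the limiting mean field is unknown, and it determines the frequencies responsible for the damping. For the Vlasov--HMF model, perturbations of size $\ep$ of such states are controlled in \cite{FRS} up to times of order $\ep^{-1}$. For the non-Hamiltonian Kuramoto model there are global results \cite{DFG}, \cite{Die}, based like ours on a Volterra equation. A further difficulty in \eqref{eq:CP} is that the frequency is stationary on a sphere. Free phase mixing therefore gives only the non-integrable rate $t^{-1/2}$.

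Our main result is Theorem~\ref{thm:main}. Under the assumptions (A1)--(A3) below, every radial perturbation of size $\ep\ll1$ of a superconducting state satisfies
\[
\|\e^{-\i\theta(t)}\Delta(t)-\Delta^\infty\|+|\theta'(t)-\mu^\infty|\le C\ep(1+t)^{-3/2},\qquad t\ge0,
\]
with a suitable phase $\theta$, and the solution scatters to a nearby stationary state. In Section~\ref{sec:ex} we verify the assumptions for two classes of interactions, which gives the unconditional Corollary~\ref{cor}. For separable interactions a single explicit number $\Theta$ decides whether the Penrose condition holds, and the Volkov--Kogan model corresponds to its borderline value. The exponent $3/2$ is optimal by Proposition~\ref{prop:sharp}. For local potentials outside the dilute regime, (A2) and (A3) remain hypotheses.

We regard \eqref{eq:CP} as a linear system with time-dependent coefficients. We diagonalise its main part, integrate a diagonal term exactly, and expand the rest in a Peano--Baker series, as is done for hyperbolic systems in \cite{Yag}, \cite{RW}. This gives the representation of Theorem~\ref{thm:rep}. The threshold is treated by a half-order derivative in Lemma~\ref{lem:half}. The resulting gain from $t^{-1/2}$ to $t^{-3/2}$ is analogous to local decay for non-resonant Schr\"odinger operators on the line \cite{Mur}. The device of freezing the modulation parameters at the end of the time interval is that of Buslaev and Perelman \cite{BP}.

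\section{Prerequisites}

\subsection{Function spaces}
All functions of $p$ are radial. We write $\jb t=1+|t|$ and use the bilinear pairing $(\varphi,\psi)=\int\varphi\psi\d p$. The dot product on $\mathbb C^3$ is bilinear too. Real spaces and operators are complexified without change of notation. Let
\[
Y=C^8_b(\R^3),\qquad X=Y\cap W^{8,1}(\R^3),
\]
and let $Z$ be the completion of $L^1(\R^3)$ in the weak norm
\[
\|\psi\|_Z=\sup\{|(\psi,g)|:\|g\|_Y\le1\}.
\]
Elements of $Y$ are bounded multipliers on $X$, $Y$ and $Z$. The normalised surface measure of the sphere $|p|=r$ belongs to $Z$ and depends continuously on $r>0$.

For functions of time, $*$ is convolution on $\R_+$ and $\widehat F(\lambda)=\int_0^\infty\e^{-\lambda t}F(t)\d t$. If $F$ is defined on $[0,T]$ with values in a Banach space, we set
\[
\tn F=\sup_{0\le t\le T}\jb t^{3/2}\|F(t)\|.
\]
Constants implied by $\lesssim$ never depend on $T$.

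\subsection{Basic assumptions}

{\bf (A1)} {\sl Smooth pair interaction.} The kernel $W(p,p')$ is real, symmetric and invariant under simultaneous rotations, and $|\partial^\alpha W(p,p')|\le C_\alpha\jb{p-p'}^{-4}$ for all $\alpha$.

\medskip
This includes separable kernels $f(p)f(p')$ and local potentials $v$, for which $-W$ is multiplication by $v$ in position space. Here $f$ and $v$ are real radial Schwartz functions. After averaging over rotations of $p'$, the map $p'\mapsto W(\cdot,p')$ belongs to $C^8_b(\R^3;X)$. By duality, $W:Z\to X$ is bounded.

A {\em superconducting state} is given by $\mu^\circ\in\R$, a real Schwartz function $\Delta^\circ\not\equiv0$ and a positive function $n\in Y$ such that, with $\xi=p^2-\mu^\circ$,
\begin{equation}\label{eq:gap}
E^\circ=\sqrt{\xi^2+(\Delta^\circ)^2}>0,\qquad \Delta^\circ=W\zeta,\qquad\zeta=n\Delta^\circ/E^\circ .
\end{equation}
We put $b^\circ=(\Delta^\circ,0,\xi)$ and $S^\circ=-nb^\circ/E^\circ$. Rotating $S^\circ$ about the third axis with angular velocity $\mu^\circ$ gives a solution of \eqref{eq:CP}. For $n=\tanh(E^\circ/2\vartheta)$, equation \eqref{eq:gap} is the BCS gap equation at temperature $\vartheta$, with $n=1$ for $\vartheta=0$.

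\medskip
{\bf (A2)} {\sl Non-degenerate dispersion.} As a function of $r=|p|$, $E^\circ$ has non-zero second derivative at $r=0$. In $r>0$ it has either no critical point (the {\em BEC case}) or exactly one, which is a non-degenerate minimum (the {\em BCS case}).

\medskip
Let $X_\perp=\{y\in X:(y,\zeta)=0\}$. Since $(\Delta^\circ,\zeta)>0$, there is a projection $\Pi$ of $X$ onto $X_\perp$ along $\Delta^\circ$. Elements of
\[
\X=X\times X_\perp\times\R
\]
are regarded as vector fields with constant third component. For $h\in\X$ and $\Re\lambda>0$ define
\begin{equation}\label{eq:D}
\Dc(\lambda)h=\big(h_1+W\sigma_1,\ h_2+\Pi W\sigma_2,\ (\lambda+1)^2(\sigma_3,1)\big),\quad\text{where}\quad\lambda\sigma=b^\circ\times\sigma+h\times S^\circ .
\end{equation}

{\bf (A3)} {\sl Penrose condition.} The operators $\Dc(\lambda)$ are invertible on $\X$, with inverses bounded uniformly in $\Re\lambda>0$.

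\begin{rem}
The field $\sigma$ is the linear response of the state to $h$. The first two entries of \eqref{eq:D} linearise the gap equation with the phase symmetry factored out. The third linearises the particle number, normalised to have a limit as $\lambda\to\infty$. Thus (A3) excludes growing modes, undamped collective modes and threshold resonances.
\end{rem}

We always take data with $\ep=\|S_{\rm in}-S^\circ\|_{X^3}<\infty$. For a prescribed gap function, \eqref{eq:CP} is a rotation at each $p$. Solutions $S,S'$ for two gap functions therefore satisfy
\[
|S-S'|(t,p)\le|S-S'|(0,p)+\|S(0)\|_{L^\infty}\int_0^t|\Delta-\Delta'|(s,p)\d s .
\]
As $W:L^1\to X$ is bounded, Picard iteration gives a unique global solution with $S-S^\circ\in C(\R_+;L^1)$. By Gronwall's inequality, its $L^1$-distance from the rotating state $S^\circ$ is at most $C\e^{Ct}\ep$.

\section{Representation of solutions}

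In this section we assume (A1) and (A2).

\subsection{The rotating frame}
As long as $(\Delta(t),\zeta)=-(S_1+\i S_2,\Delta^\circ)$ is non-zero, let $\theta(t)$ be its continuous argument, with $\theta(0)=O(\ep)$. We multiply $S_1+\i S_2$ by $\e^{-\i\theta(t)}$ and keep the letter $S$ for the result. Then $(S_2,\Delta^\circ)=0$ and
\[
\partial_tS=b\times S,\qquad b=q(t)+(0,0,p^2),\qquad q(t)=(-WS_1,-WS_2,-\theta')\in\X .
\]
Differentiating the constraint, and using the symmetry of $W$, we find
\begin{equation}\label{eq:cons}
((b\times S)_2,\Delta^\circ)=0,\qquad \partial_t(S_3-S_3^\circ,1)=(b_1,S_2)-(b_2,S_1)=0 .
\end{equation}
The first identity determines $\theta'$. It shows that $q(t)$ is a smooth function of $S(t)-S^\circ\in L^1$. Put $q^\circ=(\Delta^\circ,0,-\mu^\circ)$. For every $T_0$, and $\ep$ small depending on $T_0$, we obtain
\begin{equation}\label{eq:short}
\|q(t)-q^\circ\|\le C(T_0)\ep,\qquad0\le t\le T_0 .
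\end{equation}

For a bounded field $R$, and for $q\in\X$ with $b=q+(0,0,p^2)$, define bounded operators $B_R:\X\to\X$ and $L_q:Z^3\to\X$ by
\begin{align*}
B_Rh&=\big(h_1,\ h_2,\ ((h\times R)_2,\Delta^\circ)\big),\\
L_q\sigma&=\big(W\sigma_1,\ \Pi W\sigma_2,\ ((b\times\sigma)_2+2\sigma_2,\Delta^\circ)+(\sigma_3,1)\big).
\end{align*}
The operator $B=B_{S^\circ}$ is triangular with diagonal $I$, $I$, $-(\zeta,\Delta^\circ)$, so it is invertible. By \eqref{eq:cons}, the quantity $((b\times S)_2+2S_2,\Delta^\circ)+(S_3-S_3^\circ,1)$ is constant along the solution. Together with the definition of $q(t)$ this gives, for any two times $t$ and $T$,
\begin{equation}\label{eq:self}
B_{S(t)}\big(q(t)-q(T)\big)+L_{q(T)}\big(S(t)-S(T)\big)=0 .
\end{equation}
For $\sigma$ as in \eqref{eq:D} we have $\lambda(\sigma_3,1)=(\sigma_2,\Delta^\circ)$, because $(h_2,\zeta)=0$. Hence
\begin{equation}\label{eq:D2}
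\Dc(\lambda)h=Bh+L_{q^\circ}\sigma .
\end{equation}

\subsection{Diagonalisation}
From now on $q$ is a fixed element of a small neighbourhood of $q^\circ$ in $\X$, and
\[
b=q+(0,0,p^2),\qquad E=|b|,\qquad e^0=b/E .
\]
All estimates will be uniform in $q$. Let $e'$ be the normalised projection of $(0,1,0)$ onto the plane orthogonal to $e^0$, and let $e^\pm=(e'\mp\i\,e^0\times e')/\sqrt2$. Then
\[
b\times e^\pm=\pm\i Ee^\pm,\qquad e^+\cdot e^-=1,\qquad e^+\times e^-=\i e^0 .
\]
The functions $E-p^2$, $e^0$, $e^\pm$ belong to $Y$, and the third components $e_3^\pm$ belong to $X$. All are Lipschitz in $q$. In particular $h\mapsto h\cdot e^\pm$ maps $\X$ boundedly to $X$. For $q=q^\circ$,
\begin{equation}\label{eq:frame}
e^\pm=2^{-1/2}\big(\pm\i\xi/E,\ 1,\ \mp\i\Delta^\circ/E\big).
\end{equation}

Assumption (A2) persists for $E$. In the BCS case let $r_*$ be the critical radius of $E$, let $\varphi_*$ be the value of a function $\varphi$ there, and let $\delta_*\in Z$ be the normalised measure on $|p|=r_*$. In the BEC case we set $\varphi_*=0$ and $\delta_*=0$.

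Consider a solution of $\partial_tS=(b+h(t))\times S$ with real $h\in C([0,T];\X)$. Write
\[
S=\psi e^++\bar\psi e^-+\rho e^0,\qquad a=h\cdot e^0\in Y,\qquad\beta=h\cdot e^-\in X .
\]
The equation becomes
\begin{equation}\label{eq:psi}
\partial_t\psi=\i(E+a)\psi-\i\beta\rho,\qquad\partial_t\rho=2\Im(\bar\beta\psi).
\end{equation}
The value of $a$ on the critical sphere would cause a logarithmic loss if treated as a perturbation, so we integrate it exactly. With $A(t)=\int_0^ta_*(s)\d s$, $u=\e^{-\i A}\psi$ and $\tilde\beta=\e^{-\i A}\beta$, we get
\begin{equation}\label{eq:u}
\partial_tu=\i Eu+\i(a-a_*)u-\i\tilde\beta\rho,\qquad\partial_t\rho=2\Im(\bar{\tilde\beta}u).
\end{equation}

\subsection{Solving the diagonalised system}

\begin{thm}\label{thm:rep}
Let $N=\tn h$ be sufficiently small and let $\|u(0)\|_X+\|\rho(0)\|_Y\lesssim1$. Then for $0\le t\le T$
\[
u(t)=\e^{\i tE}u^\sharp(t)+\int_{-t}^t\e^{\i\tau E}u^\flat(t,\tau)\d\tau,\qquad
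\rho(t)=\rho(0)+\int_{-t}^t\e^{\i\tau E}\rho^\flat(t,\tau)\d\tau,
\]
where
\[
\|u^\sharp(t)\|_X\lesssim\|u(0)\|_X,\qquad\|u^\flat(t,\tau)\|_X\lesssim N\jb{t-\tau}^{-3/2},\qquad\|\rho^\flat(t,\tau)\|_X\lesssim N\jb\tau^{-3/2}.
\]
\end{thm}

\begin{proof}
With $(U_1,U_0,U_{-1})=(u,\rho,\bar u)$, system \eqref{eq:u} reads $\partial_tU_j=\i jEU_j+\sum_kR_{jk}U_k$. Here $R_{00}=0$, the diagonal entries are $O(N\jb t^{-3/2})$ in $Y$, and the other entries obey the same bound in $X$. The Peano--Baker series for $U_j(t)$ is the sum over $l\ge0$ and $j_1,\dots,j_l\in\{0,\pm1\}$ of
\[
\int_{t>t_1>\dots>t_l>0}\e^{\i\tau E}R_{j_0j_1}(t_1)\cdots R_{j_{l-1}j_l}(t_l)U_{j_l}(0)\d t_1\cdots\d t_l,\qquad\tau=\sum_{k=0}^lj_k(t_k-t_{k+1}),
\]
where $j_0=j$, $t_0=t$ and $t_{l+1}=0$. Note that $|\tau|\le t$. The terms with all $j_k=j$ add up to $\e^{\i jtE}\exp(\int_0^tR_{jj})U_j(0)$. This gives the first term in each formula.

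For any other term, let $k$ be the least index with $j_k\ne j$. Then $|jt-\tau|\le2t_k$, so
\[
\|R_{j_{k-1}j_k}(t_k)\|_X\lesssim N\jb{jt-\tau}^{-3/2}.
\]
Moreover $|\partial\tau/\partial t_k|=|j_k-j|\ge1$. We use $\tau$ in place of $t_k$ as a variable of integration, estimate the remaining factors in $Y$, and integrate them over their own times. The term takes the form $\int_{-t}^t\e^{\i\tau E}\varphi(\tau)\d\tau$ with $\|\varphi(\tau)\|_X\le(CN)^l\jb{jt-\tau}^{-3/2}$. There are at most $3^l$ terms of order $l\ge1$, so the series converges for small $N$ with the stated bounds.
\end{proof}

\subsection{Treatment of the threshold}
In the BCS case put
\[
\kappa(\tau)=4\pi r_*^2\big(2\pi/E''(r_*)\big)^{1/2}\,\e^{\i\tau E_*}(1-\i\tau)^{-1/2}.
\]
In the BEC case put $\kappa=0$.

\begin{lem}\label{lem:disp}
For $\varphi\in X$ and $\tau\in\R$,
\[
\|\e^{\i\tau E}\varphi-\kappa(\tau)\varphi_*\delta_*\|_Z\lesssim\jb\tau^{-3/2}\|\varphi\|_X .
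\]
The operator $\e^{\i\tau E}:X\to Z$ is norm continuous in $\tau\ne0$.
\end{lem}

\begin{proof}
Let $|\tau|\ge1$ and $\|g\|_Y\le1$. We split $\int\e^{\i\tau E}\varphi g\d p$ by a radial partition of unity. Near $p=0$, Theorem~\ref{thm:sp} in dimension three gives $O(|\tau|^{-3/2})$. Near $|p|=r_*$, the same theorem in the radial variable gives $\kappa(\tau)\varphi_*g_*+O(|\tau|^{-3/2})$. Elsewhere, $\nabla E/|\nabla E|^2$ and its first two derivatives are $O(\jb p^{-1})$, and two integrations by parts give $O(|\tau|^{-2})$.

For any $\tau\neq0$, one integration by parts bounds the smoothly cut off part $|p|\ge R$ by $C(|\tau|R)^{-1}\|\varphi\|_X$. The remaining part is norm continuous in $\tau$, which proves the last assertion.
\end{proof}

Let $P\psi=(\psi,1)\delta_*$, a projection in $Z$. For $Z$-valued functions on $\R_+$ define
\[
MF=F-m*PF,\qquad m(t)=\frac{\e^{\i tE_*}}\pi\int_0^1\e^{-xt}\sqrt{\frac x{1-x}}\d x .
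\]
Then $|m(t)|\lesssim\jb t^{-3/2}$. Since $\frac1\pi\int_0^1(x(1-x))^{-1/2}(\lambda+x)^{-1}\d x=(\lambda(\lambda+1))^{-1/2}$, the Laplace symbol of $M$ is
\begin{equation}\label{eq:M}
\widehat M(\lambda)=I-P+\Big(\frac{\lambda-\i E_*}{\lambda-\i E_*+1}\Big)^{1/2}P .
\end{equation}
In the BEC case $M$ is the identity.

\begin{lem}\label{lem:half}
Let $\varphi\in X$, $\tau\in\R$ and $F(t)=\e^{\i(t+\tau)E}\varphi$ for $t\ge0$. Then
\[
\|MF(t)\|_Z\lesssim\frac{\|\varphi\|_X}{\jb{t+\tau}^{3/2}}+\frac{\jb\tau^{1/2}\,|\varphi_*|}{\jb t^{1/2}\jb{t+\tau}} .
\]
\end{lem}

\begin{proof}
We have
\begin{equation}\label{eq:conv}
\int_\R\jb{t-s}^{-3/2}\jb s^{-3/2}\d s\lesssim\jb t^{-3/2},\qquad t\in\R,
\end{equation}
so the remainder in Lemma~\ref{lem:disp} contributes the first term. Up to a bounded factor and the modulation $\e^{\i tE_*}$, the function $\kappa(t+\tau)$ equals $(t+c)^{-1/2}$ with $c=\tau+\i$. Its Riemann--Liouville derivative of order $1/2$, the operator with symbol $\lambda^{1/2}$, is
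\[
\partial_t\int_0^t\frac{\d s}{\sqrt{\pi(t-s)(s+c)}}=\frac{\sqrt c}{\sqrt{\pi t}\,(t+c)} .
\]
Indeed, for $c>0$ the integral equals $2\pi^{-1/2}\arctan\sqrt{t/c}$, and both sides are analytic in $c\notin(-\infty,0]$. The symbol $(\lambda+1)^{-1/2}$ corresponds to convolution with $\e^{-t}(\pi t)^{-1/2}$. Since $|t+c|\le\jb{t-s}|s+c|$, the result is bounded by
\[
\frac{|c|^{1/2}}{|t+c|}\int_0^t\frac{\jb{t-s}\,\e^{-(t-s)}}{\sqrt{(t-s)s}}\d s\lesssim\frac{\jb\tau^{1/2}}{\jb{t+\tau}\jb t^{1/2}}.\qedhere
\]
\end{proof}

We define $K(t):\X\to Z$ and $V:Z\to\X$ by
\[
K(t)h=\i n\,\e^{\i tE}\,h\cdot e^-,\qquad V\psi=L_q(\psi e^+).
\]
We also write $K^+,V^+,M^+$ for $K,V,M$, and $K^-,V^-,M^-$ for their complex conjugates. Lemma~\ref{lem:half} with $\tau=0$ shows that the kernels $G^\pm=M^\pm K^\pm$ satisfy
\begin{equation}\label{eq:G}
\|G^\pm(t)\|\lesssim\jb t^{-3/2}.
\end{equation}
By \eqref{eq:D2}, the operator
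\begin{equation}\label{eq:Dq}
\Dc_q(\lambda)=B+V^+\widehat{K^+}(\lambda)+V^-\widehat{K^-}(\lambda)
\end{equation}
equals $\Dc(\lambda)$ for $q=q^\circ$. By \eqref{eq:M} and \eqref{eq:G} it extends continuously to $\Re\lambda\ge0$, except at $\pm\i E_*$ in the BCS case, and it tends to $B$ as $\lambda\to\infty$.

We shall need two non-degeneracy properties in the BCS case with $q=q^\circ$. At $r_*$ we have $2r\xi+\Delta^\circ\partial_r\Delta^\circ=0$ and $E>0$, so $\Delta^\circ_*\ne0$. By \eqref{eq:frame}, therefore,
\begin{equation}\label{eq:nondeg}
(e^-_3)_*\ne0,\qquad(V\delta_*)_3=2^{-1/2}\Delta^\circ_*\,(2+\i E_*-\i/E_*)\ne0 .
\end{equation}

\section{Examples}\label{sec:ex}

We verify the assumptions for two families of interactions. Throughout this section $q=q^\circ$.

\subsection{Separable interactions}\label{sec:sep}
Let $W(p,p')=f(p)f(p')$ with a positive Schwartz function $f$, which includes the coupling constant. Then $\Delta^\circ=df$ for a number $d\neq0$, and \eqref{eq:gap} says that $\mathrm d\nu=nf^2E^{-1}\d p$ is a probability measure. Put $x=p^2$ and $g(x)=E^2$. Under (A2) the function $g$ attains its minimum $g_0$ on $[0,\infty)$ at a single point $x_0$. Define
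\[
\Theta=\int\frac{(x-x_0)^2}{g(x)-g_0}\d\nu .
\]

\begin{prop}\label{prop:sep}
Assume (A2). If $\Theta<1$, then (A3) holds. In the BCS case this condition is also necessary.
\end{prop}

\begin{proof}
Since $\Pi W=0$, the operator $\Dc(\lambda)-I$ has its range in the plane $\X_0$ of all $h=(\alpha f,0,\gamma/d)$. Let $z=-\lambda^2$. For such $h$, \eqref{eq:frame} gives
\[
\sigma_1=-\frac{nf\xi(\alpha\xi-\gamma)}{E(g-z)},\qquad\sigma_3=\frac{dnf^2(\alpha\xi-\gamma)}{E(g-z)} .
\]
Hence $\Dc(\lambda)h=(\alpha'f,0,(\lambda+1)^2d\gamma')$, where
\begin{equation}\label{eq:2x2}
\alpha'=(1-J_2)\alpha+J_1\gamma,\qquad\gamma'=J_1\alpha-J_0\gamma,\qquad J_k=\int\frac{\xi^k\d\nu}{g-z}.
\end{equation}
The determinant of this system is $-D$, with $D=J_0(1-J_2)+J_1^2$.

We first show that $D\ne0$ for $\Re\lambda\ge0$, leaving aside $\pm\i E_*$ in the BCS case. Suppose $(\alpha,\gamma)\ne0$ is a null vector of \eqref{eq:2x2}. Then
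\begin{equation}\label{eq:null}
\int\frac{\alpha\xi-\gamma}{g-z}\d\nu=0,\qquad\int\frac{|\alpha\xi-\gamma|^2}{g-z}\d\nu=|\alpha|^2,
\end{equation}
where the integrals are boundary values if $z>g_0$. For non-real $z$, the imaginary part of the second identity gives a contradiction.

Let $z\le g_0$, with equality allowed only in the BEC case. Then $(g-z)^{-1}\d\nu$ is a finite positive measure, so $\alpha\neq0$ and we may take $\alpha=1$. By the first identity $\gamma$ is the mean of $\xi$ for this measure, and so it minimises the second integral. Therefore $1\le\int(x-x_0)^2(g-z)^{-1}\d\nu\le\Theta$, a contradiction.

Let $z>g_0$. By (A2) the equation $g(x)=z$ has one or two positive roots, and they are simple. The imaginary part of the second identity in \eqref{eq:null} forces $\alpha\xi-\gamma$ to vanish at each of them. So there is only one, say $x_1$, and $\alpha\xi-\gamma=\alpha(x-x_1)$ with $\alpha\ne0$. But then $(x-x_1)/(g-z)$ is positive for $x>0$ and $\nu$-integrable. This contradicts the first identity.

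Since $\Dc(\lambda)\to B$ at infinity, it remains to bound the inverse near $\i E_*$ in the BCS case; the point $-\i E_*$ follows by conjugation. Define $\tilde J_k$ like $J_k$, with $x-x_0$ in place of $\xi$. The expression $J_0J_2-J_1^2$ is invariant under this shift, so
\begin{equation}\label{eq:DJ}
D/J_0=1-\tilde J_2+\tilde J_1^2/J_0 .
\end{equation}
By Lemma~\ref{lem:disp}, $\tilde J_1$ and $\tilde J_2$ are continuous at $\i E_*$, while $|J_0|$ is comparable to $|\lambda-\i E_*|^{-1/2}$. Thus $D/J_0\to1-\Theta>0$. All entries of \eqref{eq:2x2} are $O(|J_0|)$, so the inverse on $\X_0$ stays bounded.

Given a general $F\in\X$, use \eqref{eq:nondeg} to choose $h'=F+(0,0,c)$ with $(h'\cdot e^-)_*=0$ and $|c|\lesssim\|F\|$. By Lemma~\ref{lem:disp} and \eqref{eq:Dq}, $\|\Dc(\lambda)h'\|\lesssim\|F\|$ near $\i E_*$. As $F-\Dc(\lambda)h'\in\X_0$, this proves (A3).

For the converse, note that
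\begin{equation}\label{eq:inv}
\big(\Dc(\lambda)^{-1}(f,0,0)\big)_1=(J_0/D)f .
\end{equation}
If $\Theta=1$, this is unbounded as $\lambda\to\i E_*$. If $\Theta>1$, then $D/J_0$ is negative for $z$ just below $g_0$. It is positive at $z=0$, where $J_2<1$. So $D$ vanishes at some $z\in(0,g_0)$, and (A3) fails.
\end{proof}

\begin{prop}\label{prop:convex}
Let $f(p)^2=w(p^2)$ with $w$ convex on $[0,\infty)$. Then every superconducting state with $2\mu^\circ\ne d^2w'(0)$ satisfies (A2) and (A3). This includes all states with $\mu^\circ\ge0$, and these belong to the BCS case.
\end{prop}

\begin{proof}
We have $g=(x-\mu^\circ)^2+d^2w$, so $g''\ge2$ and $g'(0)=d^2w'(0)-2\mu^\circ\ne0$. This gives (A2). The function $w$ is positive, convex and tends to zero, so $w'<0$. Hence $g'(0)<0$ if $\mu^\circ\ge0$. Finally,
\[
g(x)-g_0-(x-x_0)^2=g'(x_0)(x-x_0)+d^2\big(w(x)-w(x_0)-w'(x_0)(x-x_0)\big).
\]
Both terms on the right are non-negative on $[0,\infty)$, and the second is positive for large $x$. Since $\nu$ is a probability measure, $\Theta<1$.
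\end{proof}

\begin{rem}
The Gaussian form factors $f=c\,\e^{-\ell p^2}$ are covered for all $c,\ell>0$. If formally $w$ is affine, then $\Theta=1$ in the BCS case. These are the known integrable separable models, cf.\ \cite{SSY}, and they include the model of \cite{VK}. The zero of $D$ for $\Theta>1$ is the Higgs mode of \cite{BL07}. The role of the curvature of $w$ was noticed in \cite{Bar} for the particle-hole symmetric linearised problem.
\end{rem}

\subsection{Local potentials at low density}
Let $-W$ be multiplication by a real radial Schwartz function $v$ in position space, so that $H=p^2-W$ is the Schr\"odinger operator with potential $v$.

\begin{prop}\label{prop:loc}
Suppose that $H$ has exactly one negative eigenvalue $-\omega$ on radial functions, and that $-y''+vy=0$, $y(0)=0$, has no non-zero bounded solution on $(0,\infty)$. Let $\phi$ be the real normalised eigenfunction and $f_0=(p^2+\omega)\phi$. Then there is a branch of superconducting states with $n=1$, $\Delta^\circ=df_d$ and $\mu^\circ=\mu_d$, such that $(f_d,\mu_d)\to(f_0,-\omega)$ in $X\times\R$ as $d\to0$. For small $d>0$ these states satisfy (A2) and (A3).
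\end{prop}

\begin{proof}
In this proof $\xi_0=p^2+\omega$. The function $f_0=W\phi$ is a Schwartz function. For bounded $k$ tending to zero at infinity, $\varphi\mapsto W(k\varphi)$ is compact on $X$, as one sees by truncating $k$. We solve
\[
f=W\big(f\,((p^2-\mu)^2+d^2f^2)^{-1/2}\big),\qquad(f-f_0,\phi)=0
\]
near $(f,\mu,d)=(f_0,-\omega,0)$. The linearisation in $(f,\mu)$ is Fredholm of index zero. An element of its kernel satisfies $f'-W(f'/\xi_0)=\mu'W(\phi/\xi_0)$ and $(f',\phi)=0$. Pairing with $\phi$ gives $\mu'=0$. Then $f'$ is a multiple of $f_0$, hence zero. The implicit function theorem yields the branch, and iterating the gap equation shows that $f_d$ is a Schwartz function. Since $E-\xi_0\to0$ in $Y$, (A2) holds and we are in the BEC case.

Put $h_3=\gamma/d$ and divide the third component of $\Dc(\lambda)h$ by $d$. This does not affect (A3) for fixed $d$. As $d\to0$ we have $\zeta/d\to\phi$, and $\Pi$ converges to the projection $\Pi_0$ onto $\{y:(y,\phi)=0\}$ along $f_0$. We identify this space with $X_\perp$ by means of $\Pi$. By \eqref{eq:frame}, the rescaled operators $B$ and $V^\pm K^\pm(t)$ converge for each $t$, and the limit of $B$ is invertible. By the proof of Lemma~\ref{lem:disp} the kernels are $O(\jb t^{-3/2})$ uniformly in $d$. So the rescaled $\Dc(\lambda)$ converges, uniformly in $\Re\lambda\ge0$, to
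\[
\Dc^0(\lambda)(h_1,h_2,\gamma)=\big(h_1+W\sigma_1,\ h_2+\Pi_0W\sigma_2,\ -(\lambda+1)^2(\sigma_1,\phi)\big),
\]
where
\[
\sigma_\pm=\sigma_1\pm\i\sigma_2=-(\xi_0\pm\i\lambda)^{-1}(h_1\pm\i h_2-\gamma\phi).
\]
For $\Re\lambda=0$ the resolvents are boundary values. The operator $\Dc^0(\lambda)$ is continuous in $\lambda$, is Fredholm of index zero, and has an invertible limit at infinity. It therefore suffices to prove that it is injective for $\Re\lambda\ge0$.

For an element of the kernel, $(\sigma_1,\phi)=0$. Pairing $\xi_0\sigma_2+\lambda\sigma_1=-h_2$ with $\phi$ gives $(W\sigma_2,\phi)=(\sigma_2,f_0)=0$. Hence $h_j=-W\sigma_j$ for $j=1,2$, and $(H+\omega\pm\i\lambda)\sigma_\pm=\gamma\phi$. Pairing with $\phi$ gives $\gamma=\pm\i\lambda(\sigma_\pm,\phi)$. So $\chi_\pm=\sigma_\pm-(\sigma_\pm,\phi)\phi$ satisfies
\[
\chi_\pm=(\xi_0\pm\i\lambda)^{-1}W\chi_\pm .
\]
In position space $\chi_\pm$ has the form $y(r)/r$, where $-y''+vy=zy$, $y(0)=0$ and $z=-\omega\mp\i\lambda$. If $z\notin[0,\infty)$, then $\chi_\pm$ is square integrable and orthogonal to $\phi$, so it vanishes. If $z=0$, then $y$ is bounded and vanishes by assumption. If $z>0$, then $y$ is a multiple of a Jost solution, asymptotic to $\e^{\i\sqrt zr}$ or $\e^{-\i\sqrt zr}$. The constant $\Im(\bar yy')$ is zero at $r=0$, so again $y=0$.

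Thus $\sigma_1$ and $\sigma_2$ are multiples of $\phi$. The two orthogonality relations give $\sigma_1=\sigma_2=0$, and then $h_1=h_2=0$ and $\gamma=0$.
\end{proof}

\section{Decay estimates}

We begin with the linear problem. Its source $\Psi$ may decay only like $t^{-1/2}$, since the estimate involves $M\Psi$ alone.

\begin{prop}\label{prop:lin}
Assume (A1)--(A3), and let $q$ be sufficiently close to $q^\circ$. Let $h\in C([0,T];\X)$ be real, let $u\in C([0,T];Z)$, and suppose that
\begin{equation}\label{eq:lin}
Bh+2\Re Vu=F+F^c,\qquad u=K*h+\Psi,
\end{equation}
with a real constant $F^c\in\X$. Then
\begin{equation}\label{eq:linest}
\tn h+\tn u\lesssim\tn F+\tn{M\Psi}
\end{equation}
holds in each of the following cases:
\begin{enumerate}
\item[(i)] $F^c=0$;
\item[(ii)] $h(T)=0$ and $T\ge T_1$, where $T_1$ depends only on $W$ and the state.
\end{enumerate}
\end{prop}

\begin{proof}
(i) We apply $M$ to the second equation and adjoin its conjugate. This gives a Volterra system for $(h,u^+,u^-)=(h,u,\bar u)$ in $\X\times Z\times Z$, with symbol
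\[
\mathbb M(\lambda)(h,u^+,u^-)=\big(Bh+V^+u^++V^-u^-,\ \ \widehat{M^+}u^+-\widehat{G^+}h,\ \ \widehat{M^-}u^--\widehat{G^-}h\big).
\]
Its instantaneous part is invertible and continuous in $q$. Its kernel is $O(\jb t^{-3/2})$ by \eqref{eq:G}. The kernel is continuous in $q$ for each $t$, and hence also in $L^1(\R_+)$. By Lemma~\ref{lem:volt} it suffices to invert $\mathbb M(\lambda)$ for $q=q^\circ$ and $\Re\lambda\ge0$. By continuity, it is enough to bound its inverse uniformly in $\Re\lambda>0$.

For $\Re\lambda>0$ the operators $\widehat{M^\pm}$ are invertible and the Schur complement is $\Dc(\lambda)$. So $\mathbb M(\lambda)$ is invertible, and (A3) gives the uniform bound except near $\pm\i E_*$ in the BCS case. By symmetry, let $\lambda$ be near $\i E_*$, and let $\mathbb M(\lambda)(h,u^+,u^-)=(\Phi^0,\Phi^+,\Phi^-)$ have norm at most one.

By Lemma~\ref{lem:disp} and \eqref{eq:M}, $P\widehat{G^+}(\i E_*)h$ equals $(nh\cdot e^-)_*\delta_*$ times a non-zero constant. By \eqref{eq:nondeg} we can therefore choose $h'=(0,0,c)$ with $c=O(1)$ such that $P(\Phi^++\widehat{G^+}h')=0$. Now
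\[
\widehat{M^+}\big(u^+-\widehat{K^+}(h-h')\big)=\Phi^++\widehat{G^+}h',
\]
and $\widehat{M^+}$ is the identity on $\ker P$. Hence $u^+=\widehat{K^+}(h-h')+O(1)$. Also $u^-=\widehat{K^-}(h-h')+O(1)$, because $\widehat{M^-}$ has a bounded inverse near $\i E_*$. The first row gives $\Dc(\lambda)(h-h')=O(1)$, so $h=O(1)$ by (A3). The last two rows now bound $u^-$ and $(I-P)u^+$. Finally, the first row bounds $Pu^+$, since $V\delta_*\ne0$ by \eqref{eq:nondeg}.

(ii) By (A3) and continuity, $\Dc_q(0)$ has a uniformly bounded inverse. Put
\[
h^c=\Dc_q(0)^{-1}F^c,\qquad u^c=\widehat K(0)h^c=-nE^{-1}\,h^c\cdot e^-\in X .
\]
Then $K*h^c=u^c-\e^{\i tE}u^c$. So $(h-h^c,u-u^c)$ solves \eqref{eq:lin} without $F^c$, and with $\Psi-\e^{\i tE}u^c$ in place of $\Psi$. By (i) and Lemma~\ref{lem:half},
\[
\tn{h-h^c}+\tn{u-u^c}\lesssim\tn F+\tn{M\Psi}+\|h^c\| .
\]
Since $h(T)=0$, we have $\jb T^{3/2}\|h^c\|\le\tn{h-h^c}$. For large $T$ the last term is therefore absorbed. The same inequality bounds $\tn{h^c}+\tn{u^c}$, and \eqref{eq:linest} follows.
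\end{proof}

We can now prove the main result.

\begin{thm}\label{thm:main}
Assume (A1)--(A3). There are $\ep_0,C>0$ such that the following holds whenever $\ep=\|S_{\rm in}-S^\circ\|_{X^3}\le\ep_0$. There exist a real function $\theta\in C^1(\R_+)$ and a real solution $(\mu^\infty,\Delta^\infty,n^\infty)\in\R\times X\times L^\infty$ of the gap equation \eqref{eq:gap}, within distance $C\ep$ of $(\mu^\circ,\Delta^\circ,n)$, such that the gap function of \eqref{eq:CP} satisfies
\begin{equation}\label{eq:main}
\|\e^{-\i\theta(t)}\Delta(t)-\Delta^\infty\|_X+|\theta'(t)-\mu^\infty|\le C\ep\jb t^{-3/2},\qquad t\ge0 .
\end{equation}
Let $S^\infty$, $E^\infty$ and $e^+$ be associated with the limiting state. Then there is $\psi^\infty\in L^1\cap L^\infty$ such that, in the frame rotated by $\theta(t)$,
\begin{align}
\|S(t)-S^\infty\|_{Z^3}&\le C\ep\jb t^{-3/2},\label{eq:weak}\\
\big\|S(t)-S^\infty-2\Re\big(\e^{\i tE^\infty}\psi^\infty e^+\big)\big\|_{L^1\cap L^\infty}&\le C\ep\jb t^{-1/2}.\label{eq:scat}
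\end{align}
\end{thm}

\begin{proof}
{\bf Step 1.} As long as the rotating frame is defined on $[0,T]$, the quantity
\[
N(T)=\sup_{0\le t\le T}\jb t^{3/2}\|q(t)-q(T)\|
\]
is continuous in $T$. We shall choose a large $T_0\ge T_1$, then a small $\delta$, and then $\ep_0$. Implied constants do not depend on these choices. For $T\le T_0$, \eqref{eq:short} gives $N(T)\le C(T_0)\ep$. Suppose now that $T\ge T_0$ and $N=N(T)\le\delta$.

We diagonalise at $q=q(T)$, with $h(t)=q(t)-q(T)$. Put $\eta=\ep+N$ and $\ep'=\ep+\|q-q^\circ\|$. Comparing $q$ with $q(0)$ and with $q(T_0)$ gives
\begin{equation}\label{eq:drift}
\ep'\lesssim\eta,\qquad\ep'\le C(T_0)\ep+T_0^{-3/2}N .
\end{equation}
Since $b\cdot e^-=0$, we have $S^\circ\cdot e^-=(n/E^\circ)(q-q^\circ)\cdot e^-$. Hence
\[
\|u(0)\|_X+\|\rho(0)+n\|_Y\lesssim\ep' .
\]
Theorem~\ref{thm:rep} applies, and it gives $\|S(t)-S^\circ\|_{L^\infty}\lesssim\eta$ on $[0,T]$. Also $|A(t)|\lesssim N$.

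By \eqref{eq:self} and \eqref{eq:u}, the pair $(h,u)$ solves \eqref{eq:lin} with $F^c=2\Re V\psi(T)$ and
\begin{align*}
F&=(B-B_{S(t)})h+2\Re\big((1-\e^{\i A})Vu\big)-L_q\big((\rho(t)-\rho(T))e^0\big),\\
\Psi&=\e^{\i tE}u(0)+\Psi_1+\Psi_2+\Psi_3,\qquad\Psi_j(t)=\int_0^t\e^{\i(t-s)E}Q_j(s)\d s,
\end{align*}
where
\[
Q_1=\i(a-a_*)u,\qquad Q_2=-\i\big(\tilde\beta\rho(0)+n\beta\big),\qquad Q_3=-\i\tilde\beta\big(\rho-\rho(0)\big).
\]

{\bf Step 2.} We estimate the sources. The equation for $\rho$ gives
\begin{equation}\label{eq:rho}
\|\rho(t)-\rho(T)\|_Z\lesssim\int_t^T\|h(s)\|\,\|u(s)\|_Z\d s\lesssim N\tn u\jb t^{-2}.
\end{equation}
Therefore $\tn F\lesssim\eta N+N\tn u$.

The operator $M$ commutes with time delays, so Lemma~\ref{lem:half} can be applied under the integrals defining $\Psi_j$. We have $\|Q_2(s)\|_X\lesssim\eta N\jb s^{-3/2}$. The case $\tau=0$ of the lemma and \eqref{eq:conv} give
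\[
\tn{M(\e^{\i tE}u(0))}\lesssim\ep',\qquad\tn{M\Psi_2}\lesssim\eta N .
\]

In $\Psi_1$ we insert the representation of $u$ from Theorem~\ref{thm:rep}. All amplitudes contain the factor $a-a_*$, so the second term in Lemma~\ref{lem:half} is absent. By \eqref{eq:conv},
\[
\|M\Psi_1(t)\|_Z\lesssim\eta N\int_0^t\jb s^{-3/2}\Big(\jb t^{-3/2}+\int_{-s}^s\frac{\d\tau}{\jb{s-\tau}^{3/2}\jb{t-s+\tau}^{3/2}}\Big)\d s\lesssim\eta N\jb t^{-3/2}.
\]

In $\Psi_3$ we insert the representation of $\rho$. With $s'=t-s$ we obtain
\[
\|M\Psi_3(t)\|_Z\lesssim N^2\int_0^t\jb s^{-3/2}\int_{-s}^s\Big(\frac1{\jb\tau^{3/2}\jb{s'+\tau}^{3/2}}+\frac1{\jb{s'}^{1/2}\jb\tau\jb{s'+\tau}}\Big)\d\tau\d s .
\]
Here the restriction $|\tau|\le s$ is essential. It gives
\[
\int_{-s}^s\frac{\d\tau}{\jb\tau\jb{s'+\tau}}\lesssim\frac{\log(2+\min(s,s'))}{\jb{s'}} .
\]
Indeed, for $s\le s'/2$ we use $\jb{s'+\tau}\gtrsim\jb{s'}$. For $s>s'/2$ we use that the integral over $\R$ is $O(\jb{s'}^{-1}\log(2+s'))$. By the symmetry between $s$ and $s'$,
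\[
\|M\Psi_3(t)\|_Z\lesssim N^2\int_0^{t/2}\frac{\log(2+s)}{\jb s^{3/2}\jb{t-s}^{3/2}}\d s\lesssim N^2\jb t^{-3/2}.
\]

{\bf Step 3.} Since $h(T)=0$, Proposition~\ref{prop:lin}(ii) and \eqref{eq:drift} give
\[
N+\tn u\le C_1\big(C(T_0)\ep+T_0^{-3/2}N+(\ep+\delta)N+\delta\tn u\big).
\]
Choose $T_0$ with $C_1T_0^{-3/2}\le1/4$, and then $\delta$ and $\ep_0$ with $C_1(\ep_0+\delta)\le1/4$. As $\tn u$ is finite, we obtain
\begin{equation}\label{eq:boot}
N(T)+\tn u\le C_2\ep .
\end{equation}
After decreasing $\ep_0$, this improves the assumption to $N(T)\le\delta/2$. It also keeps $q(T)$ within $O(\ep)$ of $q^\circ$, so $(\Delta(T),\zeta)$ stays away from zero. By continuity the frame is defined for all times, and \eqref{eq:boot} holds for all $T\ge T_0$.

{\bf Step 4.} By \eqref{eq:boot}, $q(t)$ has a limit $q^\infty$, and $\|q(t)-q^\infty\|\le C\ep\jb t^{-3/2}$. We now diagonalise at $q^\infty$. Letting $T\to\infty$ in \eqref{eq:boot} for fixed $t$ gives $\|\psi(t)\|_Z\le C\ep\jb t^{-3/2}$. By \eqref{eq:psi}, the time derivatives of $\e^{-\i tE}\psi$ and $\rho$ are $O(\ep\jb t^{-3/2})$ in $L^1\cap L^\infty$. These functions therefore have limits $\psi^\infty$ and $-n^\infty$. This proves \eqref{eq:scat} with $S^\infty=-n^\infty e^0$. Estimate \eqref{eq:weak} follows as in \eqref{eq:rho}. Passing to the limit in $q_j=-WS_j$ gives
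\[
q^\infty_j=W(n^\infty q^\infty_j/E^\infty),\qquad j=1,2 .
\]

It remains to see that $y=q_2^\infty$ vanishes. By \eqref{eq:frame} and the last identity,
\[
\Dc(0)(0,y,0)=\big(0,\ y-\Pi W(ny/E^\circ),\ 0\big)=\big(0,\ \Pi W((n^\infty/E^\infty-n/E^\circ)y),\ 0\big).
\]
So (A3) gives $\|y\|_X\le C\ep\|y\|_X$, and $y=0$. Writing $q^\infty=(\Delta^\infty,0,-\mu^\infty)$ we obtain \eqref{eq:main}.
\end{proof}

Combining this with Propositions~\ref{prop:convex} and~\ref{prop:loc} removes the hypotheses (A2) and (A3).

\begin{cor}\label{cor}
The conclusions of Theorem~\ref{thm:main} hold for the following states.
\begin{enumerate}
\item[(i)] Every superconducting state with $\mu^\circ\ge0$ of a separable interaction $f(p)f(p')$, where $f$ is a positive Schwartz function and $f^2$ is convex in $p^2$. In particular they hold for the thermal equilibria, at any coupling and any temperature below the critical one.
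\item[(ii)] The dilute states of the local potentials in Proposition~\ref{prop:loc}.
\end{enumerate}
\end{cor}

\begin{rem}
For separable interactions \eqref{eq:main} also holds for non-radial perturbations. The field $b$ is then still radial, and the spherical means of $S$ solve \eqref{eq:CP} with the same gap function.
\end{rem}

We conclude by showing that the rate cannot be improved.

\begin{prop}\label{prop:sharp}
Consider a separable interaction in the BCS case with $\Theta<1$. Then Theorem~\ref{thm:main} is false if the exponent $3/2$ in \eqref{eq:main} is replaced by a larger one.
\end{prop}

\begin{proof}
We use the notation of Section~\ref{sec:sep}. Let $k=\Dc(0)^{-1}(f,0,0)\in\X_0$, and let $\sigma^0=2\Re((\widehat K(0)k)e^+)$ be the static response to $k$. Then
\[
b^\circ\times\sigma^0+k\times S^\circ=0,\qquad\sigma_2^0=0,\qquad(\sigma^0_3,1)=0 .
\]
Take $S_{\rm in}=S^\circ+\epsilon\sigma^0$. Let $h(t)$ and $\sigma(t)$ be the derivatives of $q(t)$ and $S(t)$ in $\epsilon$ at $\epsilon=0$, which exist by Gronwall's inequality. They satisfy
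\[
\partial_t\sigma=b^\circ\times\sigma+h\times S^\circ,\qquad\sigma(0)=\sigma^0,\qquad Bh+L_{q^\circ}\sigma=0 .
\]
Subtracting $(k,\sigma^0)$ and taking Laplace transforms gives $\Dc(\lambda)(\lambda\widehat h-k)=-(f,0,0)$. By \eqref{eq:inv},
\[
\lambda\widehat{h_1}(\lambda)=k_1-(J_0/D)f .
\]

Suppose that \eqref{eq:main} holds with a larger exponent. Since $|q_1(t)|=|\Delta(t)|$, dividing by $\epsilon$ and letting $\epsilon\to0$ shows that $h_1(t)$ converges at that faster rate. Then $J_0/D$ is H\"older continuous of order greater than $1/2$ on the imaginary axis near $\i E_*$, and so is its reciprocal. But for $z\uparrow g_0$, \eqref{eq:DJ} gives
\[
\frac D{J_0}-(1-\Theta)\ge\Theta-\tilde J_2=(g_0-z)\int\frac{(x-x_0)^2\d\nu}{(g-g_0)(g-z)}\gtrsim(g_0-z)^{1/2}.
\]
This is a contradiction.
\end{proof}

\appendix
\section{Stationary phase and Volterra equations}

We recall the two classical results used above. The first is a consequence of the case $k=2$ of \cite[Theorem 7.7.5]{Hor}.

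\begin{thm}\label{thm:sp}
Let $\Phi$ be a real $C^8$ function with a non-degenerate critical point $x_0\in\R^l$, and let $a\in C^4$ be supported in a sufficiently small fixed neighbourhood of $x_0$. Then for $\tau\ge1$
\[
\Big|\int\e^{\i\tau\Phi}a\d x-\Big(\frac{2\pi}\tau\Big)^{l/2}\frac{\e^{\i\tau\Phi(x_0)+\frac{\i\pi}4\operatorname{sgn}\Phi''(x_0)}}{|\det\Phi''(x_0)|^{1/2}}\,a(x_0)\Big|\le C\big(\tau^{-l/2-1}+\tau^{-2}\big)\|a\|_{C^4}.
\]
The constant is uniform under small $C^8$ perturbations of $\Phi$.
\end{thm}

The second is the operator-valued Paley--Wiener theorem, see \cite[Theorem 0.7]{Pru}. Let $\mathcal B$ be the algebra of bounded operators on a complex Banach space.

\begin{thm}\label{thm:PW}
Let $\mathbb K\in L^1(\R_+;\mathcal B)$, and let $I+\widehat{\mathbb K}(\lambda)$ be invertible for all $\Re\lambda\ge0$. Then $I+\mathbb K*$ has an inverse of the form $I+\mathbb L*$ with $\mathbb L\in L^1(\R_+;\mathcal B)$.
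\end{thm}

We need the following weighted consequence.

\begin{lem}\label{lem:volt}
Let $\mathbb J\in\mathcal B$ be invertible and let $\mathbb K\in L^1(\R_+;\mathcal B)$ satisfy $\|\mathbb K(t)\|\le C_0\jb t^{-3/2}$. Suppose that $\mathbb J+\widehat{\mathbb K}(\lambda)$ is invertible for $\Re\lambda\ge0$. Then
\[
\tn U\le C\tn{\mathbb JU+\mathbb K*U}
\]
for all $T$ and all continuous $U$ on $[0,T]$. For fixed $C_0$, the estimate persists uniformly under small perturbations of $(\mathbb J,\mathbb K)$ in $\mathcal B\times L^1$.
\end{lem}

\begin{proof}
By Theorem~\ref{thm:PW} and a Neumann series, $\mathbb J+\mathbb K*$ has an inverse bounded on $L^1(0,T)$ and on $L^\infty(0,T)$, uniformly in $T$ and under such perturbations. With $F=\mathbb JU+\mathbb K*U$ this gives $\|U\|_{L^1}\lesssim\tn F$. Let $w(t)=\jb t^{3/2}$. Then
\[
(\mathbb J+\mathbb K*)(wU)(t)=w(t)F(t)-\int_0^t(w(t)-w(s))\mathbb K(t-s)U(s)\d s,
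\]
and $w(t)-w(s)\lesssim\jb{t-s}^{3/2}+\jb{t-s}\jb s^{1/2}$. Hence, for any $R\ge1$,
\[
\tn U\lesssim\tn F+\sup_{t\le T}\int_0^t\frac{\jb s^{1/2}\|U(s)\|}{\jb{t-s}^{1/2}}\d s\lesssim R^{1/2}\tn F+R^{-1/2}\tn U .
\]
In the last step we split the integral at $s=R$ and used $\int_0^t((t-s)s)^{-1/2}\d s=\pi$. A large $R$ completes the proof.
\end{proof}

\end{document}
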